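\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\bg}{\mathbf g}
\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\mass}{mass}

\begin{document}

\title[Superrigidity of hyperplane complements]
{Measure equivalence superrigidity of real hyperbolic hyperplane complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

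\begin{abstract}
Let $G$ be the fundamental group of the complement of a nonempty compact
totally geodesic codimension two submanifold in a finite volume real
hyperbolic $n$-manifold, $n>3$. We show that every countable group measure
equivalent to $G$ is virtually isomorphic to $G$, with no integrability
assumption. Also $G$ has finite index in its abstract commensurator, and
every second countable locally compact group containing $G$ as a lattice is
compact-by-discrete. The last step of the proof uses the Hilbert--Smith
conjecture for $S^{n-1}$, proved by Pardon for $n=4$ and in a recent
preprint of OpenAI in general.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a connected complete real hyperbolic $n$-manifold of finite
volume, and let $S\subset M$ be a nonempty compact totally geodesic
submanifold of codimension two, connected or not. Then $M\setminus S$ is the
interior of a compact aspherical manifold $N$, and we set $G=\pi_1(N)$.
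Belegradek proved in \cite[Theorem 1.1]{Bel} that $G$ is hyperbolic relative
to the boundary subgroups, with relatively hyperbolic boundary $S^{n-1}$, and
deduced a list of rigidity properties. The last item on the list, part (14),
says that for $n>3$ the group $G$ is a lattice in a real Lie group only in a
trivial way. He also showed that $\mathrm{Out}(G)$ is finite
\cite[Corollary 1.3]{Bel}. We prove a much stronger rigidity property, of
which these two statements are special cases.

Countable groups $G$ and $\Lambda$ are \emph{measure equivalent} if they have
a \emph{coupling}. This is a nonzero standard $\sigma$-finite measure space
with commuting free measure preserving actions of $G$ on the left and
$\Lambda$ on the right, each with a fundamental domain of finite measure.
For example, a second countable locally compact group is a coupling of any
two of its lattices. The \emph{abstract commensurator} $\Comm(G)$ is the
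discrete group of isomorphisms between finite index subgroups of $G$, where
two are identified if they agree on a finite index subgroup.

\begin{thm}\label{thm:main}
If $n>3$, then the following hold.\newline
\textup{(1)} The natural map $G\to\Comm(G)$ is injective, and its image has
finite index.\newline
\textup{(2)} Every countable group measure equivalent to $G$ admits a
homomorphism to $\Comm(G)$ with finite kernel and image of finite
index.\newline
\textup{(3)} If $G$ is a lattice in a second countable locally compact group
$L$, then $G\to\Comm(G)$ extends to a continuous homomorphism
$L\to\Comm(G)$ with compact kernel.
\end{thm}

Nothing is assumed about arithmeticity or cubulation of $M$, the normal
injectivity radius of $S$, or integrability of the coupling. The range of
dimensions is optimal. If $n\le 3$, then $G$ is a lattice in
$\mathrm{Iso}(\mathbf H^n)$, so (2) and (3) fail. Part (1) fails when this
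lattice is arithmetic, e.g.\ when $S$ is the core of a long Dehn filling of
the figure eight knot complement.

The key technical result is the following.

\begin{thm}\label{thm:lc}
Suppose that $n>3$ and $M$ is orientable. Then $G$ is a cocompact lattice in
a second countable totally disconnected locally compact group $H$ such
that\newline
\textup{(i)} every coupling $\Omega$ of $G$ with itself admits a measurable
map $\Psi\colon\Omega\to H$ with $\Psi(gxh)=g\Psi(x)h$ for $g,h\in G$ and
almost all $x\in\Omega$;\newline
\textup{(ii)} an open finite index subgroup of $H$ acts faithfully and
continuously on $S^{n-1}$.
\end{thm}

To pass to Theorem~\ref{thm:main} we use the Hilbert--Smith conjecture:
\emph{a second countable locally compact group acting faithfully and
continuously on a connected manifold is a Lie group}. For $3$-manifolds,
which covers $n=4$, this is a theorem of Pardon~\cite{Par}. For $n>4$ we rely
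on the preprint~\cite{OAI}. The proof of Theorem~\ref{thm:lc} uses neither.

The deduction of rigidity from a statement like (i) is due to
Furman~\cite{Fur1,Fur2}, who treated higher rank lattices. Kida~\cite{Kid}
proved the analog of Theorem~\ref{thm:main}(2) for mapping class groups. The
closest earlier work is that of Bader--Furman--Sauer~\cite{BFS1}, who proved
rigidity of \emph{integrable} couplings of real hyperbolic lattices by
following the volume class through the coupling. We use this idea, together
with the straightening of simplices of Gromov and Thurston~\cite{Gro}.
The structure theorem of~\cite{BFS2} applies to lattice embeddings of $G$ but
leaves open the totally disconnected ones, which part (3) handles.
The Hilbert--Smith conjecture was used to prove discreteness of uniform groups
of quasi-isometries by Mj~\cite{Mj}. Related to part (1) are the finite index
rigidity theorem for relatively hyperbolic groups in~\cite{LRS}, and the
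study of commensurators of hyperbolic groups through their average distortion
in~\cite{LKM}.

Here is an outline of the proof of Theorem~\ref{thm:lc}. A coupling gives a
random permutation $f$ of the horoballs lying over $S$. Geodesic simplices of
dimension at least two have bounded volume, so $f$ has a degree. Without
integrability the degree might vanish; we show that it does not, by combining
an $L^1$ estimate for $1$-forms with Poincar\'e duality for $\ell^2$-Betti
numbers. We then pull back a bump form by $f$. Since the stabilizer of a
horoball is nonamenable, the pullback has to charge a bounded neighborhood of
the preimage of that horoball, with constants independent of the coupling.
Hence $f$ keeps some horoballs close together with definite probability, and
averaging over all couplings produces an invariant locally finite graph.

\begin{rmk}
Belegradek asked whether $G$ is quasi-isometrically rigid
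\cite[Question 1.6]{Bel}. We do not settle this. By Gromov's criterion, a
finitely generated group quasi-isometric to $G$ acts properly and cocompactly
on a locally compact space, commuting with a similar action of $G$.
Theorem~\ref{thm:main}(2) applies when this space has a nonzero invariant
Radon measure, which need not be the case in general. We also do not identify
the finitely many cosets of $G$ in $\Comm(G)$ geometrically.
\end{rmk}

{\bf Structure of the paper.}
Section~\ref{sec:chains} compares differential forms with cochains on the set
of horoballs. In Section~\ref{sec:perm} couplings are turned into random
permutations. Their degree is studied in Section~\ref{sec:degree}, and the
uniform estimate is proved in Section~\ref{sec:estimate}.
Sections~\ref{sec:lc} and~\ref{sec:main} contain the proofs of
Theorems~\ref{thm:lc} and~\ref{thm:main}. Two lemmas on integrable forms are
in Appendix~\ref{app:forms}, and the $\ell^2$ argument is in
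Appendix~\ref{app:l2}.

\section{Horoballs, chains and forms}\label{sec:chains}

From now on $n>3$, and $M$ is oriented except at the end of
Section~\ref{sec:main}. The letter $C$ denotes constants that depend only on
$(M,S)$ and on fixed auxiliary choices. Further dependence is shown by
subscripts. No constant depends on a coupling.

By \cite[Sections 3--4]{Bel} and rescaling, $M\setminus S$ has a complete
finite volume metric of $\sec\le-1$. It has constant curvature in the cusps of
$M$, and every end has a warped product neighborhood whose lifts to the
universal cover $X$ are horoballs. The sphere $\partial X$ is the relatively
hyperbolic boundary of $G$. Let $\Pi\subset\partial X$ be the set of centers
of these horoballs, and let $\cS\subset\Pi$ consist of those lying over $S$.
The set $\cS$ is infinite. Within these horoballs fix, $G$-equivariantly,
closed horoballs $B_p\subset\mathrm{Int}\,B_p'$ centered at $p\in\Pi$, with
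the $B'_p$ pairwise disjoint. Put
\[
X_0=X\setminus\bigcup_{p\in\Pi}\mathrm{Int}\,B_p,\qquad
X_1=X\setminus\bigcup_{p\in\cS}B_p .
\]
Thus $X_0/G=N$, and $X_1$ is open and connected. Let $D$ be the intersection
of $X_1$ with a Dirichlet domain for $G$. It has finite volume.

An element of $G$ fixing two points of $\Pi$ fixes the shortest segment
between their horoballs, so it is trivial. As $G$ is torsion free, it acts
freely on the finite subsets of $\Pi$ with at least two elements.

For $p\in\Pi\setminus\cS$ the stabilizer $G_p$ is virtually
$\mathbb Z^{n-1}$. For $p\in\cS$ it is the fundamental group of a virtually
trivial circle bundle over a closed hyperbolic $(n-2)$-manifold
\cite[Proposition 2.1]{Bel}. Hence it is one-ended and nonamenable, and the
fiber generates an infinite cyclic normal subgroup $A_p$. Suppose that $G_p$,
$p\in\cS$, acts freely on a measure space, preserving the measure, with a
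measurable fundamental domain. Applying the failure of Reiter's condition to
each orbit gives
\begin{equation}\label{eq:reiter}
\|a\|_1\le C_p\sum_s\|a\circ s-a\|_1\qquad(a\in L^1),
\end{equation}
where $s$ runs over a fixed finite generating set of $G_p$.

For $p\in\cS$, the geodesics issuing from $p$ identify $X$ with
$\partial B_p\times\R$ so that $B_p=\{t\le0\}$ and the metric is
$dt^2+\bg_t$. Since $\sec\le-1$,
\begin{equation}\label{eq:expand}
\bg_s\ge e^{2(s-t)}\bg_t\qquad(s\ge t).
\end{equation}
By \emph{Stokes' theorem} we mean the fact that $\int d\eta=0$ on a complete
oriented manifold whenever $\eta$ and $d\eta$ are integrable.

Fix a connected $G$-invariant graph with vertex set $\cS$ and finitely many
orbits of edges. Diameters of subsets of $\cS$ refer to its path metric.

\begin{lem}\label{lem:partition}
There is a smooth locally finite $G$-equivariant partition of unity
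$\{\beta_p\}_{p\in\cS}$ on $X$ such that $\beta_p=1$ on $B_p'$,
$\sum_p|d\beta_p|\le C$, and the function
$x\mapsto\diam\{p:x\in\operatorname{supp}\beta_p\}$ is integrable on $D$.
\end{lem}

\begin{proof}
As $G$ acts freely and cocompactly on $X_0$, there is an equivariant partition
with $\beta_p=1$ on $B'_p$ that is independent of the height in each $B_q$,
$q\notin\cS$. Write such a horoball as $\{(y,h):h\ge1\}$ in the upper half
space model. On it, replace $\beta_p(y)$ by
$\int\beta_p(y+\epsilon(h)z)\varphi(z)\,dz$. Here $\varphi$ is a smooth
compactly supported radial probability density, and $\epsilon$ is smooth,
zero near $h=1$, and equal to $h$ for large $h$. Differentiating the
convolution kernel bounds $\sum|d\beta_p|$ in the hyperbolic metric. The
diameter in question is $O(h)$, while the volume element is a multiple of
$h^{-n}\,dy\,dh$.
\end{proof}

Let $\cC_k$ be the space of real oriented $k$-chains of the full simplex on
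$\cS$, and let $\bar\cC_k$ be its completion in the $\ell^1$ norm. Cochains
are alternating functions on $\cS^{k+1}$. For a simplex $\sigma$ and
$y\in\bar\cC_k$, let $\cone_\sigma y$ be the average of the cones on $y$ from
the vertices of $\sigma$. Then $\|\cone_\sigma y\|\le\|y\|$, and
$\partial\cone_\sigma y=y$ if $y$ is a cycle of positive degree.

Whitney's formula turns a cochain $c$ into a form on $X$:
\[
\Phi c=\sum_{p_0,\dots,p_k}c(p_0,\dots,p_k)\,
\beta_{p_0}\,d\beta_{p_1}\wedge\dots\wedge d\beta_{p_k},
\qquad d\Phi=\Phi\delta .
\]
For a tuple $\sigma=(p_0,\dots,p_k)$ of distinct points, $1\le k\le n$, put
$w_\sigma=\beta_{p_0}|d\beta_{p_1}|\cdots|d\beta_{p_k}|$. These functions
vanish on $B'_p$ for $p\in\cS$, and
\begin{equation}\label{eq:weights}
|\Phi c|\le\sum_\sigma w_\sigma|c(\sigma)|,\qquad
\sum_\sigma w_\sigma\le C,\qquad
\int_D\sum_\sigma w_\sigma\diam\sigma<\infty .
\end{equation}
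For a Lipschitz singular chain $y$ in $X$ define $\Phi_*y\in\cC_*$ by
$c(\Phi_*y)=\int_y\Phi c$. Then $\|\Phi_*y\|\le C\mass(y)$, where mass is
volume counted with multiplicity.

To go in the other direction we straighten. A \emph{geodesic simplex} is an
iterated geodesic cone on a tuple of points of $X$. Since $\sec\le-1$, a
geodesic $k$-simplex with $k\ge2$ has mass at most $\pi/(k-1)!$,
see~\cite{IY}.

\begin{lem}\label{lem:str}
To each oriented simplex $\sigma$ of dimension $k\ge1$ with vertices in $\Pi$
one can assign, $G$-equivariantly, a signed sum $\str\sigma$ of at most $C_k$
geodesic $k$-simplices, with the following properties. The chain $\str(p,q)$
is the shortest segment from $B_p$ to $B_q$. For $k\ge2$ the chain
$\partial\str\sigma-\str\partial\sigma$ lies in $\bigcup_{p\in\sigma}B_p$.
\end{lem}

\begin{proof}
By freeness it is enough to treat one oriented simplex $\sigma$ in each orbit.
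Let $k\ge2$. By induction $\partial\str\partial\sigma$ is a sum of reduced
cycles, one in each $B_p$, $p\in\sigma$. Cone each of them off inside its
convex horoball, and subtract these cones from $\str\partial\sigma$. The
result is a cycle, and $\str\sigma$ is a geodesic cone bounded by it.
\end{proof}

Let $B=\bigcup_{p\in\cS}B_p$. The complex $\cC_{\ge1}=\cC_*/\cC_0$ and the
Lipschitz singular complex of $(X,B)$ are free over $\R G$. Both have homology
only in degree one, where it is the kernel of the augmentation $\cC_0\to\R$,
and $\str$ and $\Phi_*$ induce the identity on it. So \emph{they are inverse
equivariant chain homotopy equivalences}.

For a form $\eta$ vanishing on $B$ define the cochain
$I\eta(\sigma)=\int_{\str\sigma}\eta$. Then $\delta I=Id$. Let
$\sd\colon\cC_*\to\cC_*$ be $\Phi_*\str$ in positive degrees and the identity
in degree zero. This is an equivariant chain map, and
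\begin{equation}\label{eq:sd}
\mass(\str\sigma)\le C,\qquad\|\sd\sigma\|\le C
\qquad\text{if }2\le\dim\sigma\le n.
\end{equation}

Fix a smooth $n$-form $\omega$ of integral one with compact support in
$\mathrm{Int}\,X_0$. Put $\omega_0=\sum_gg^*\omega$ and $c_0=I\omega_0$. Thus
$c_0$ is a bounded $G$-invariant cocycle.

\begin{lem}\label{lem:one}
$\int_D\Phi c_0=1$.
\end{lem}

\begin{proof}
The same formula defines $c_0$ as a bounded cocycle on the full simplex on
$\Pi$. Choose a smooth locally finite equivariant partition of unity
$\{\bar\beta_p\}_{p\in\Pi}$ with $\bar\beta_p=1$ on $B'_p$, and let
$\bar\Phi$ be its Whitney map. The above homotopy equivalence, with $\Pi$ in
place of $\cS$, shows that $\bar\Phi c_0$ and $\omega_0$ have the same class
in $H^n(N,\partial N)$. So $\int_D\bar\Phi c_0=1$. Now apply Whitney's formula
to the partition $(1-s)\beta+s\bar\beta$ on $X\times[0,1]$ and integrate in
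$s$. This exhibits $\Phi c_0-\bar\Phi c_0$ as the differential of a bounded
invariant form, and Stokes' theorem on $X/G$ finishes the proof.
\end{proof}

\section{Couplings permute the horoballs}\label{sec:perm}

Let $\Sigma$ be the Polish group of all permutations of $\cS$. It contains
$G$ as a discrete subgroup.

\begin{lem}\label{lem:icc}
A finite measure on $\Sigma$ that is invariant under conjugation by a finite
index subgroup $G'$ of $G$ is concentrated at the identity.
\end{lem}

\begin{proof}
Its image under $f\mapsto fp$ is a finite measure on $\cS$ invariant under the
infinite group $G'\cap G_p$, which acts freely on $\cS\setminus\{p\}$.
\end{proof}

The next proof follows the argument of Adams~\cite{Ada}. Results of this kind
can also be obtained from biexactness, see~\cite{Sak,CTY}.

\begin{prop}\label{prop:perm}
Every coupling $\Omega$ of $G$ with itself admits a measurable map
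$\Psi\colon\Omega\to\Sigma$ with $\Psi(gxh)=g\Psi(x)h$ almost everywhere.
\end{prop}

\begin{proof}
Fix $p\in\cS$. Call a measurable map on $\Omega$ \emph{admissible} if it is
equivariant for the left $G$-action and invariant for the right $A_p$-action.
Let $T$ be a free Borel $G$-space with a Borel fundamental domain. Then no
admissible map to probability measures on $T$ exists on an invariant set of
positive measure. Indeed, the mass of the fundamental domain would be a
nonzero $A_p$-invariant function in $L^1(\Omega)$, whereas $A_p$ is infinite
and has a fundamental domain in $\Omega$.

Since $A_p$ is amenable, there is an admissible map to probability measures on
$\partial X$. The action of $G$ on distinct triples in $\partial X$ is free
and proper, so almost every value of such a map is supported on at most two
points. Thus admissible maps to nonempty finite subsets of $\partial X$ exist,
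and their values have at most two points. They are closed under unions, so
there is an essentially largest one, $F_p$. As $G_p$ normalizes $A_p$, the map
$F_p$ is $G_p$-invariant.

We claim that $F_p(x)\subset\cS$ almost everywhere. There are Borel maps
$\nu_k\colon\partial X\setminus\cS\to\mathrm{Prob}(G)$ with
$\|\nu_k(g\xi)-g\nu_k(\xi)\|_1\to0$ for all $g$ and $\xi$. On
$\Pi\setminus\cS$ use F\o lner sets of the stabilizers. For $\xi\notin\Pi$,
normalize the function $g\mapsto\int_0^k\varphi(g^{-1}\gamma(t))\,dt$. Here
$\gamma$ is the ray from a base point to $\xi$, and $\varphi\ge0$ is a
compactly supported Lipschitz function whose translates sum to at least $1$ on
the $1$-neighborhood of $X_0$. The total mass tends to infinity because
$\gamma$ keeps returning to $X_0$. A change of base point changes the function
by a bounded amount in $\ell^1$, because asymptotic rays converge
exponentially.

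Now let $x$ run over a left fundamental domain of the set where
$F_p\not\subset\cS$. Define $a_k(g^{-1}x)$ to be the average of
$\nu_k(\xi)(g)$ over $\xi\in F_p(x)\setminus\cS$. Then $\|a_k\|_1$ is the
measure of this domain. By dominated convergence $\|a_k\circ s-a_k\|_1\to0$
for each $s\in G_p$ acting on the right. So \eqref{eq:reiter} proves the
claim.

As $G$ acts freely on two-point subsets of $\cS$, the set $F_p(x)$ is a single
point, which we call $\Psi(x)p$. Maximality gives $F_p(xh)=F_{hp}(x)$, so
$\Psi$ is equivariant on both sides. It remains to show that $\Psi(x)$ is a
bijection. Exchanging the two actions gives maps
$\check\Psi(x)\colon\cS\to\cS$ with
$\check\Psi(gxh)=h^{-1}\check\Psi(x)g^{-1}$. The space
$G_q\backslash\{x:\Psi(x)p=q\}$ injects into $G\backslash\Omega$, so it has
finite measure. The image of this measure under $x\mapsto\check\Psi(x)q$ is
$G_p$-invariant, hence concentrated at $p$. Thus $\check\Psi(x)\Psi(x)$ is the
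identity, and by symmetry so is $\Psi(x)\check\Psi(x)$.
\end{proof}

A \emph{normalized coupling} is a Borel measure $m$ on $\Sigma$ that is
invariant under left and right translations by $G$, and gives measure one to
fundamental domains of both actions. We write $\E$ for the integral of a left
invariant function over $G\backslash\Sigma$, and $\E'$ for the integral of a
right invariant function over $\Sigma/G$. Note that $\E$ is invariant under
right translations. For nonnegative or integrable $\varphi$ we have the
\emph{transport formula}
\begin{equation}\label{eq:mtp}
\E\sum_{g\in G}\varphi(gf)=\int\varphi\,dm=\E'\sum_{g\in G}\varphi(fg).
\end{equation}

Normalized couplings form a convex set that contains the counting measure on
$G$. The set is closed under $m\mapsto\check m$, the image under inversion. It
is also closed under convolution, where $m_1*m_2$ is the image under
multiplication of the product measure on $\Sigma\times_G\Sigma$. If $m$ is the
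image of an arbitrary coupling under $\Psi$, then a multiple of $m+\check m$
is a normalized coupling.

\section{Couplings have nonzero degree}\label{sec:degree}

Fix a normalized coupling $m$. A permutation $f\in\Sigma$ acts on chains, and
$f^*$ denotes the induced map on cochains. The operator $\Phi f^*I$ plays the
role of the pullback of forms. It satisfies
$\Phi(gfh)^*I=h^*\,\Phi f^*I\,g^*$ for $g,h\in G$.

\begin{lem}\label{lem:deg}
\textup{(a)} Let $\eta$ be a smooth compactly supported form on $X_1$ of
degree at least two, and let $\varphi\ge0$ be a bi-invariant function on
$\Sigma$. Then
\[
\E'\big[\varphi(f)\,\|\Phi f^*I\eta\|_{L^1(X)}\big]\le C_\eta\,\E\varphi .
\]
\textup{(b)} For almost every $f$ there is a number $\deg f$ such that
\[
\int_X\Phi f^*I\nu=\deg f\int_X\nu
\]
for all bounded measurable $n$-forms $\nu$ supported in finitely many
translates of $D$. The function $\deg$ is bi-invariant, and
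$\E'|\deg f|\le C$.
\end{lem}

\begin{proof}
By \eqref{eq:mtp} the left side in (a) equals
$\E\big[\varphi\int_D\sum_g|\Phi f^*Ig^*\eta|\big]$. The function
$\sum_g|g^*\eta|$ is bounded, so \eqref{eq:sd} gives
$\sum_g|Ig^*\eta(\sigma)|\le C_\eta$ for every $\sigma$. Now (a) follows from
\eqref{eq:weights}.

The same computation gives
\[
\E'\sum_\sigma\Big(\int_Xw_\sigma\Big)\mass\big((\str f\sigma)|_D\big)\le C,
\]
where $\sigma$ runs over $n$-simplices. So by the area formula, for almost
every $f$ we have $\int\Phi f^*I\nu=\int j_f\,\nu$, with a function $j_f$
that is integrable on each translate of $D$. By (a) and Stokes' theorem,
almost surely $\int j_f\,d\eta=0$ for all $\eta$ in a countable dense family
of compactly supported $(n-1)$-forms on $X_1$. Hence $j_f$ is constant on
$X_1$. Bi-invariance is clear, and the last bound is (a) for $\eta=\omega$.
\end{proof}

We have no a priori control on the chains $\sd(fp,fq)$. The next two lemmas
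replace them by integrable ones. A family of maps
$K_f\colon\cC_k\to\bar\cC_l$ is called \emph{equivariant} if
$K_{gfh}=gK_fh$ for $g,h\in G$.

\begin{lem}\label{lem:lambda}
There is a measurable equivariant family of linear maps
$\lambda_f\colon\cC_1\to\bar\cC_1$ such that
$\lambda_f\partial=\partial\sd f$ on $\cC_2$, and
$\E\|\lambda_f(p,q)\|\le C\diam\{p,q\}$.
\end{lem}

\begin{proof}
Orient the edges of the full simplex on $\cS$ in a $G$-invariant way. For an
edge $\tau$, let $W_{f,\tau}(p,q)$ be the coefficient of $\tau$ in
$\sd(fp,fq)$, and put $\alpha_{f,\tau}=\Phi W_{f,\tau}$. For every triangle
$\sigma$ we have
$\sum_\tau|\delta W_{f,\tau}(\sigma)|=\|\partial\sd f\sigma\|\le C$. Hence
\eqref{eq:mtp} and \eqref{eq:weights} give
\[
\sum_{\tau\bmod G}\E'\|d\alpha_{f,\tau}\|_{L^1(X)}
=\E\int_D\sum_\tau|d\alpha_{f,\tau}|\le C .
\]
Apply Lemma~\ref{lem:hodge} to $\alpha_{f,\tau}$, taking for $r$ the
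$f$-preimage of the initial vertex of $\tau$. We obtain functions
$u_{f,\tau}$, with a constant value $u_{f,\tau}(p)$ on each $B_p$, $p\in\cS$,
such that $b_{f,\tau}=\alpha_{f,\tau}-du_{f,\tau}$ has $L^1$ norm at most
$C\|d\alpha_{f,\tau}\|_1$. Moreover $b_{gfh,g\tau}=h^*b_{f,\tau}$. Using
\eqref{eq:mtp} again, we get
\begin{equation}\label{eq:b}
\E\int_D\sum_\tau|b_{f,\tau}|\le C .
\end{equation}
Define, at first as a formal sum,
\[
\lambda_f(p,q)=\sd(fp,fq)-\sum_\tau\big(u_{f,\tau}(q)-u_{f,\tau}(p)\big)\tau .
\]
The second term vanishes on boundaries, so $\lambda_f\partial=\partial\sd f$.
In particular $\|\lambda_f\partial y\|\le C\|y\|$ for $y\in\cC_2$.

Fix $p\ne q$ and a compact tube of parallel arcs $\gamma$ from
$\mathrm{Int}\,B_p$ to $\mathrm{Int}\,B_q$. For almost every arc,
$\lambda_f(\Phi_*\gamma)=\sum_\tau(\int_\gamma b_{f,\tau})\tau$. The cycle
$\Phi_*\gamma-(p,q)$ has norm at most $C_{p,q}$ and bounds its cone. Therefore
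\[
\|\lambda_f(p,q)\|\le C_{p,q}+\int_\gamma\sum_\tau|b_{f,\tau}| .
\]
Averaging over the tube and using \eqref{eq:b} gives
$\E\|\lambda_f(p,q)\|\le C_{p,q}$. This expectation depends only on the
$G$-orbit of $(p,q)$. It is subadditive up to an additive constant, by the
bound on $\lambda_f\partial$. Summing along a path in our graph on $\cS$
completes the proof.
\end{proof}

\begin{lem}\label{lem:boundary}
For almost every $f$ we have $\partial\lambda_f(p,q)=fq-fp$ for all $p,q$.
\end{lem}

\begin{proof}
For $r\in\cS$ let $\theta_{f,r}(p,q)$ be the coefficient of the vertex $fr$ in
$\partial\lambda_f(p,q)$. Since $\partial\lambda_f\partial=0$, this is a
cocycle, so $\theta_{f,r}=\delta v_{f,r}$ for a function $v_{f,r}$ on $\cS$.
The function $e(r,x)=\E|\Phi\theta_{f,r}|(x)$ is invariant under the diagonal
action of $G$. By Lemma~\ref{lem:lambda} and \eqref{eq:weights},
\[
\sum_{r\bmod G}\int_{G_r\backslash X}e(r,x)\,dx
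=\int_D\sum_re(r,x)\,dx
\le C\int_D\sum_\sigma w_\sigma\diam\sigma<\infty .
\]
So for almost every $f$ and every $r$, the form $d\Phi v_{f,r}$ is integrable
on $U\times\R$ for each bounded $U\subset\partial B_r$. By
Lemma~\ref{lem:liouville}, $v_{f,r}$ is constant on $\cS\setminus\{r\}$. Thus
\[
\partial\lambda_f(p,q)=a_q\cdot fq-a_p\cdot fp
\]
for some numbers $a_p=a_p(f)$. The coefficients of the boundary of an $\ell^1$
chain sum to zero, so all $a_p$ equal one number $a(f)$. The function $a$ is
bi-invariant.

Suppose that $\{a\ne1\}$ has positive measure. On this set put
\[
\epsilon_f=(1-a(f))^{-1}f^{-1}(\sd f-\lambda_f)\colon\cC_1\to\bar\cC_1 .
\]
Then $\epsilon_f\partial=0$, $\partial\epsilon_f=\partial$, and
$\epsilon_{gfh}=h^{-1}\epsilon_fh$. This contradicts Lemma~\ref{lem:l2},
applied to the finite measure space $G\backslash\{a\ne1\}$.
\end{proof}

\begin{prop}\label{prop:deg}
For almost every $f$ we have $\deg f\cdot\deg(f^{-1})=1$.
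\end{prop}

\begin{proof}
Note that $\deg(f^{-1})$ is defined because $\check m$ is a normalized
coupling. Let $f'\colon\cC_*\to\bar\cC_*$ be $f$ in degree zero, $\lambda_f$
in degree one, and $\sd f$ in higher degrees. By Lemmas~\ref{lem:lambda}
and~\ref{lem:boundary} it is a chain map. Put $K_f=0$ on $\cC_0$ and,
inductively,
\[
K_f\sigma=\cone_{f\sigma}(f\sigma-f'\sigma-K_f\partial\sigma).
\]
This is an equivariant family with $f-f'=\partial K_f+K_f\partial$. By
\eqref{eq:sd} and Lemma~\ref{lem:lambda},
$\E\|K_f\sigma\|\le C\diam\sigma$ in degrees up to $n$.

The cocycle $c_f=(f^{-1})^*c_0$ is bounded uniformly in $f$. So it extends to
$\bar\cC_n$ and vanishes on $\partial\bar\cC_{n+1}$. Writing $\nu_f=\Phi c_f$,
we get
\[
c_0-f^*I\nu_f=\delta(c_f\circ K_f).
\]
Let $\varphi$ be the indicator of a bi-invariant set. The $(n-1)$-cochain
$c=\E[\varphi\cdot c_f\circ K_f]$ is $G$-invariant, has bounded coboundary,
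and satisfies $|c(\sigma)|\le C\diam\sigma$. By \eqref{eq:weights}, Stokes'
theorem applies to $\Phi c$ on $X/G$. With Lemma~\ref{lem:one} this gives the
first equality in
\begin{align*}
\E\varphi
&=\E\Big[\varphi\int_D\Phi f^*I\nu_f\Big]
=\E'\Big[\varphi\int_X\Phi f^*I(1_D\nu_f)\Big]\\
&=\E'\Big[\varphi\,\deg f\int_D\Phi(f^{-1})^*I\omega_0\Big]
=\E\big[\varphi\,\deg f\,\deg(f^{-1})\big].
\end{align*}
The second equality is \eqref{eq:mtp} for the function
$\varphi\int_D\Phi f^*I(1_D\nu_f)$, using $\nu_{gfh}=(g^{-1})^*\nu_f$. The
third is the definition of $\deg f$. The fourth is \eqref{eq:mtp} for
$\varphi\,\deg f\int_D\Phi(f^{-1})^*I\omega$. Both functions are
$m$-integrable, by \eqref{eq:weights}, \eqref{eq:sd} and
$\E'|\deg f|<\infty$. As $\varphi$ is arbitrary, the proposition follows.
\end{proof}

\section{A uniform estimate}\label{sec:estimate}

We can now normalize the pullback by setting
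$f^\#=(\deg f)^{-1}\Phi f^*I$. It commutes with $d$, and
$(gfh)^\#=h^*f^\#g^*$. Apply Lemma~\ref{lem:deg}(a) with
$\varphi=|\deg(f^{-1})|$, and note that $\E\varphi\le C$ by
Lemma~\ref{lem:deg}(b) for $\check m$. For compactly supported $\eta$ on
$X_1$ of degree at least two we obtain
\begin{equation}\label{eq:sharp}
\E'\|f^\#\eta\|_1\le C_\eta,\qquad\text{and}\qquad\int_Xf^\#\omega=1 .
\end{equation}

\begin{lem}\label{lem:near}
Let $p\in\cS$ and $R\ge1$. With $\E'$-probability at least $1-C_p/R$, the
integral of $|f^\#\omega|$ over the $2R$-neighborhood of $B_{f^{-1}p}$ is at
least $1/2$.
\end{lem}

\begin{proof}
For each $q\in\cS$ choose, $G$-equivariantly, a smooth partition of unity
$\{\phi_v\}_{v\in V_q}$ on $\partial B_q$ by compactly supported functions,
where $G_p$-translates are understood in the usual way: $V_q$ is a free
transitive $G_q$-set. Then $G$ acts freely on $V=\bigsqcup V_q$. Write $q(v)$
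for the $q$ with $v\in V_q$. Let $\rho\colon\R\to[0,1]$ be smooth, equal to
$0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. In the coordinates
$X=\partial B_{q(v)}\times\R$ put $\chi_v(y,t)=\rho(t/R)\phi_v(y)$.
By \eqref{eq:expand},
\begin{equation}\label{eq:chi}
\sum_{v\in V_q}|d\chi_v|\le C/R+Ce^{-R}\le C'/R .
\end{equation}

Let $a_v(f)=\int\chi_v\,f^\#\omega$ and $\Sigma_v=\{f:fq(v)=p\}$. Since
$a_v(fh)=a_{hv}(f)$, formula \eqref{eq:mtp} gives
\[
Z:=\E'\sum_{v\in V_{f^{-1}p}}|a_v(f)|
=\sum_{v\bmod G}\int_{\Sigma_v}|a_v|\,dm ,
\]
and $Z$ is finite by \eqref{eq:sharp}. The group $G_p$ acts on each
$\Sigma_v$ by left translations. For each generator $s$ of $G_p$ fix a
compactly supported form $\eta_s$ on $X_1$ with $d\eta_s=s^*\omega-\omega$.
By Stokes' theorem,
\[
a_v(sf)-a_v(f)=-\int d\chi_v\wedge f^\#\eta_s .
\]
Apply \eqref{eq:reiter} on each $\Sigma_v$, and then \eqref{eq:mtp},
\eqref{eq:chi} and \eqref{eq:sharp}:
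\[
Z\le C_p\sum_s\E'\int_X\sum_{v\in V_{f^{-1}p}}|d\chi_v|\,|f^\#\eta_s|
\le C'_p/R .
\]
Let $\chi$ be the sum of the $\chi_v$ over $v\in V_{f^{-1}p}$. By Markov's
inequality, $|\int\chi f^\#\omega|\le1/2$ with probability at least
$1-2C'_p/R$. In that case $\int(1-\chi)f^\#\omega\ge1/2$. Finally, $1-\chi$
takes values in $[0,1]$ and is supported in the $2R$-neighborhood of
$B_{f^{-1}p}$.
\end{proof}

For $E\subset\cS$ let $E^{(3)}$ be the set of ordered triples of distinct
points of $E$.

\begin{prop}\label{prop:triples}
There is an integer $J$ with the following property. For every $E\subset\cS$
with $J$ elements there is a finite union $\mathcal B$ of $G$-orbits in
$\cS^{(3)}$ such that every normalized coupling satisfies
\[
\sum_{\bp\in E^{(3)}}\E\,1_{\mathcal B}(f\bp)\ge\tfrac12 .
\]
\end{prop}

\begin{proof}
Let $\kappa=C_\omega$ be the constant in \eqref{eq:sharp}, and take
$J>16\kappa$. Given $E$, choose $R\ge1$ with $\sum_{p\in E}C_p/R\le1/4$. Let
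$\mathcal B$ consist of the triples whose horoballs lie within distance $2R$
of a common point of $X_1$. Such points form a set that is precompact modulo
$G$, and the family of horoballs is locally finite. So $\mathcal B$ is a
finite union of orbits.

With $\E'$-probability at least $1/2$, we have $\|f^\#\omega\|_1\le4\kappa$
and the conclusion of Lemma~\ref{lem:near} holds for all $p\in E$. The $J$
integrals in that lemma then add up to more than $2\|f^\#\omega\|_1$. Hence
some point of $X_1$ lies in three of the neighborhoods, that is,
$f^{-1}\bp\in\mathcal B$ for some $\bp\in E^{(3)}$. Apply this to $\check m$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lc}}\label{sec:lc}

The union of the supports of all normalized couplings is a subgroup of
$\Sigma$, since these couplings are closed under inversion and convolution.
Let $H$ be its closure. Then $H$ contains $G$, and (i) holds by
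Section~\ref{sec:perm}. Call a finite tuple of points of $\cS$ \emph{bounded}
if its $H$-orbit is a finite union of $G$-orbits.

{\bf Every set of $J$ points contains a bounded triple.}
Let $E$ and $\mathcal B$ be as in Proposition~\ref{prop:triples}. A normalized
coupling $m$ acts on $\ell^2(G\backslash\cS^{(3)})$ by
$T_m\xi(\bp)=\E\,\xi(f\bp)$. The matrix entries of $T_m$ are
$m\{f:f\bp=\bp'\}$, so $T_m$ is doubly stochastic, and hence a contraction.
Also $T_{m_1*m_2}=T_{m_2}T_{m_1}$. Thus the closure of the convex set of all
vectors $T_m1_{\mathcal B}$ is invariant under every $T_m$, and its unique
vector $\xi$ of least norm is fixed by every $T_m$. It follows that
\[
\sum_{\bp\bmod G}\E|\xi(f\bp)-\xi(\bp)|^2
=2\|\xi\|^2-2\langle T_m\xi,\xi\rangle=0 .
\]
So the closed subgroup of $\Sigma$ preserving $\xi$ carries all normalized
couplings, and therefore contains $H$. By Proposition~\ref{prop:triples},
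$\xi(\bp)>0$ for some $\bp\in E^{(3)}$. As $\xi$ is square summable, this
triple is bounded.

{\bf An invariant graph.}
Let $p\ne q$. A $G$-orbit of tuples contains at most one tuple that starts
with a given pair of distinct points. Hence if $(p,q,\mathbf r)$ and
$(p,q,\mathbf r')$ are bounded, then so is $(p,q,\mathbf r,\mathbf r')$. For a
bounded pair $(p,q)$, call the set $\{r:(p,q,r)\text{ is bounded}\}$ a
\emph{line}. By the last remark all tuples in a line are bounded, and
consequently two lines with two common points coincide.

Take a maximal subset of $\cS$ that contains no bounded triple of distinct
points. It has fewer than $J$ elements, and every other point lies on a line
through two of them. So finitely many lines cover all but finitely many points
of $\cS$. Every infinite line shares two points with one of these, and so
equals it. Thus the set of infinite lines is finite and nonempty, and $H$
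permutes it. Let $\cL$ be an infinite line and $H_0$ its stabilizer in $H$.
This subgroup is closed and of finite index, hence open. Put
$G_0=G\cap H_0$.

Define a graph $Y$ whose vertex set is the $H_0$-orbit of an ordered pair of
distinct points of $\cL$. The finitely generated group $G_0$ acts on it freely
with finitely many orbits. Choose finitely many edges whose $G_0$-translates
form a connected graph, and let the edges of $Y$ be all their
$H_0$-translates. An edge is a $4$-tuple in $\cL$, so there are finitely many
$G_0$-orbits of edges. Hence $Y$ is connected and locally finite, $G_0$ is a
cocompact lattice in the totally disconnected locally compact group
$\Aut(Y)$, and we have a continuous homomorphism $\iota\colon H_0\to\Aut(Y)$.

{\bf The action on the sphere.}
Suppose that no peripheral subgroup of a finitely generated relatively
hyperbolic group is itself properly relatively hyperbolic. Then every self
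quasi-isometry sends each peripheral coset within finite Hausdorff distance of
a unique peripheral coset \cite[Section 4]{BDM}. The resulting permutation of
parabolic points extends to a homeomorphism of the relatively hyperbolic
boundary \cite[Section 6]{Grf}, see also~\cite{MS}. This applies to $G$,
because each $G_p$ is virtually a product of two infinite groups.

The graph $Y$ is $G_0$-equivariantly quasi-isometric to $G$, and $\Pi$ is
dense in $\partial X$. So we get an action of $\Aut(Y)$ on $\partial X$ that
extends the action of $G_0$. It preserves $\cS$, since amenability is a
quasi-isometry invariant. Let $\theta\colon\Aut(Y)\to\Sigma$ be the resulting
homomorphism. For $p,q\in\Pi$, the set of automorphisms sending $p$ to $q$ is
a countable union of closed sets, one for each bound on the Hausdorff
distance. Hence $\theta$ and $\Aut(Y)\to\mathrm{Homeo}(\partial X)$ are Borel
homomorphisms of Polish groups, and so they are continuous.

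Let $m$ be a normalized coupling. The map $f\mapsto\theta\iota(f)f^{-1}$ on
$H_0$ is right $G_0$-invariant and turns left translation by $G_0$ into
conjugation. By Lemma~\ref{lem:icc} it is trivial $m$-almost everywhere, and
hence on $H_0\cap\operatorname{supp}m$. The union of these sets is dense in
$H_0$, so $\theta\iota(f)=f$ for all $f\in H_0$. Therefore $\iota$ is a
topological isomorphism onto a closed subgroup of $\Aut(Y)$. Thus $H_0$ is
locally compact, contains $G_0$ as a cocompact lattice, and acts faithfully
and continuously on $\partial X\cong S^{n-1}$. This proves
Theorem~\ref{thm:lc}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By the Hilbert--Smith conjecture (\cite{Par} for $n=4$, and \cite{OAI} for
$n>4$), the totally disconnected group $H_0$ is a Lie group. So $H$ is
discrete, and $G$ has finite index in $H$. The rest is Furman's argument
\cite{Fur1,Fur2}, in the form given in~\cite{BFS1}.

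(1) Conjugation defines a homomorphism $H\to\Comm(G)$. It is injective by
Lemma~\ref{lem:icc}, applied to point masses. If $\phi\in\Comm(G)$, then
$G\phi G$ with the counting measure is a coupling, and equivariance shows that
$\Psi(\phi)\in H$ induces $\phi$. Hence $H\cong\Comm(G)$.

(2) Let $\Omega$ be a coupling of $G$ with $\Lambda$. Then
$(\Omega\times\Omega)/\Lambda$ is a coupling of $G$ with itself. So there is a
map $\Psi\colon\Omega\times\Omega\to H$ with
$\Psi(gx\lambda,hy\lambda)=g\Psi(x,y)h^{-1}$. Consider the map
\[
(x,y,z)\mapsto\Psi(x,y)\Psi(y,z)\Psi(x,z)^{-1}.
\]
It is invariant under $\Lambda$ and under the actions of $G$ on $y$ and $z$,
so it descends to a space of finite measure. The action of $G$ on $x$
conjugates it. By Lemma~\ref{lem:icc} it is trivial almost everywhere. Fixing
a generic $z$ and putting $\Theta=\Psi(\cdot,z)$, we get
$\Psi(x,y)=\Theta(x)\Theta(y)^{-1}$. By $\Lambda$-invariance,
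$\Theta(x)^{-1}\Theta(x\lambda)$ is almost everywhere equal to a constant
$\rho(\lambda)$. Thus $\rho\colon\Lambda\to H$ is a homomorphism, and
$\Theta(gx\lambda)=g\Theta(x)\rho(\lambda)$.

Let $F=\Theta^{-1}(h)$ be a fiber of positive measure. Its $G$-translates are
disjoint, so its measure is finite. It is invariant under $\ker\rho$, so
$\ker\rho$ is finite. The images of the sets $gF$ in $\Omega/\Lambda$ all have
the same positive measure. They are disjoint when the elements $gh$ lie in
different left cosets of $\rho(\Lambda)$. So $Gh$ meets only finitely many of
these cosets, and $\rho(\Lambda)$ has finite index in $H$.

(3) The group $L$ is unimodular, and with its Haar measure it is a coupling of
$G$ with itself. Let $\Psi\colon L\to H$ be the equivariant map. As in (2),
Lemma~\ref{lem:icc} applied to $\Psi(xy)\Psi(y)^{-1}\Psi(x)^{-1}$ shows that
$\Psi(xy)=\Psi(x)\Psi(y)$ for almost all $(x,y)$. Such a map agrees almost
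everywhere with a continuous homomorphism \cite[Appendix B]{Zim}, which is the
identity on $G$ by equivariance. Its kernel is open and meets $G$ trivially.
So the kernel has finite Haar measure, and hence is compact.

Finally, if $M$ is not orientable, apply the above to the orientation cover,
with group $G^+$. The groups $G$ and $G^+$ are measure equivalent and have the
same abstract commensurator. The kernel of $G\to\Comm(G)$ meets $G^+$
trivially, so it is trivial because $G$ is torsion free. The homomorphism in
(3) agrees with the natural one on $G$, because $G^+$ has trivial centralizer
in $H$.\qed

\appendix

\section{Integrable forms}\label{app:forms}

Fix $r\in\cS$ and write $X=\partial B_r\times\R$. For a $k$-form $\gamma$ on
an open subset of $\partial B_r$, let $\|\gamma\|_t$ be its $L^1$ norm in the
metric $\bg_t$. This is the mass of the dual current of dimension $n-1-k$, so
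\eqref{eq:expand} gives
\begin{equation}\label{eq:decay}
\|\gamma\|_t\le e^{-(n-1-k)(s-t)}\|\gamma\|_s\qquad(s\ge t).
\end{equation}

\begin{lem}\label{lem:hodge}
Let $\alpha$ be a smooth $1$-form on $X$ that vanishes on $B_p'$ for all
$p\in\cS$, with $d\alpha\in L^1$. Then there is $u\in W^{1,1}_{loc}(X)$,
constant on each $B_p$, $p\in\cS$, with
$\|\alpha-du\|_1\le C\|d\alpha\|_1$. The form $du$ depends measurably and
$G$-equivariantly on $(\alpha,r)$.
\end{lem}

\begin{proof}
Write $d\alpha=dt\wedge\gamma_t+\zeta_t$ with $\gamma_t,\zeta_t$ forms on
$\partial B_r$. Let $b$ be the $1$-form on $X$ that equals
$-\int_t^\infty\gamma_s\,ds$ on the level $t$. By \eqref{eq:decay},
$\|b\|_1\le\|d\alpha\|_1/(n-2)$. Since $d\alpha$ is closed, the differential
of the truncated form $-\int_t^T\gamma_s\,ds$ is $d\alpha-\zeta_T$. Let
$T\to\infty$ along a sequence with $\|\zeta_T\|_T\to0$. By \eqref{eq:decay},
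$\zeta_T\to0$ in $L^1_{loc}$, so $db=d\alpha$ as distributions. Thus
$\alpha-b=du_0$ with $u_0\in W^{1,1}_{loc}$, and $du_0=-b$ on each $B'_p$.

Consider the collar $T_p=B'_p\setminus\mathrm{Int}\,B_p$. We claim that there
is a constant $u(p)$ with
\[
\int_{T_p}|u_0-u(p)|\le C\int_{T_p}|du_0|.
\]
It is unique because $T_p$ has infinite volume. The group $G_p$ acts freely
and cocompactly on $T_p$. By the local Poincar\'e inequality it is therefore
enough to prove the analogous claim for a function with summable gradient on a
Cayley graph of $G_p$. By the coarea formula, almost every superlevel set has
finite boundary. As $G_p$ is one-ended, such a set is finite or cofinite. Let
$u(p)$ be the level that separates the two cases. The linear isoperimetric
inequality of the nonamenable group $G_p$, integrated over all levels, shows
that $u(p)$ is finite and proves the claim.

Choose equivariantly smooth cutoffs $\chi_p$, equal to $1$ on $B_p$ and
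supported in $B'_p$. Then $u=u_0-\sum_{p\in\cS}\chi_p\,(u_0-u(p))$ has the
required properties.
\end{proof}

\begin{lem}\label{lem:liouville}
Let $v$ be a smooth function on $X$ that is constant on each $B_p$,
$p\in\cS$. Suppose that $dv$ is integrable on $U\times[0,\infty)$ for every
bounded open $U\subset\partial B_r$. Then $v$ takes the same value on all
$B_p$ with $p\in\cS\setminus\{r\}$.
\end{lem}

\begin{proof}
By \eqref{eq:decay} with $k=0$, the functions $v(\cdot,t)$ converge in
$L^1_{loc}(\partial B_r)$ to some $v_\infty$, and $v-v_\infty$ is integrable
on each $U\times[0,\infty)$. By \eqref{eq:decay} with $k=1$, the differentials
of $v(\cdot,t)$ tend to zero in $L^1(U)$ along a sequence $t\to\infty$. So
$v_\infty$ is constant. For $p\ne r$ the horoball $B_p$ has infinite volume.
It lies in some $U\times[0,\infty)$, because its closure in
$X\cup\partial X$ misses $r$. Hence $v=v_\infty$ on $B_p$.
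\end{proof}

\section{A lemma on $\ell^2$-cohomology}\label{app:l2}

The following is a homological version of Gaboriau's observation~\cite{Gab}
that treeable groups have no $\ell^2$-cohomology above degree one, combined
with Poincar\'e duality. We refer to \cite[Chapters 1, 7, 8]{Luc} for the
standard facts used.

\begin{lem}\label{lem:l2}
Let $G$ act on a probability space $\Omega$, preserving the measure. There is
no measurable family of linear maps $\epsilon_x\colon\cC_1\to\bar\cC_1$,
$x\in\Omega$, with
\[
\epsilon_{gx}=g\epsilon_xg^{-1},\qquad\epsilon_x\partial=0,\qquad
\partial\epsilon_x=\partial .
\]
\end{lem}

\begin{proof}
Let $\cU$ be the algebra of operators affiliated with the finite von Neumann
algebra $\mathcal M=L^\infty(\Omega)\rtimes G$, with $G$ acting by left
multiplication. The $G$-module $L^0(\Omega,\ell^2G)$ of all measurable maps
embeds in $\cU$. Indeed, such a map $\xi$ is the product of
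$1+\|\xi\|\in L^0(\Omega)\subset\cU$ and an element of
$L^2(\Omega,\ell^2G)=L^2(\mathcal M)\subset\cU$.

For a finite free chain complex over the group ring of a subgroup of $G$, the
cohomology with coefficients in $\cU$ is the image of the harmonic projection.
So it vanishes exactly when the corresponding $\ell^2$-Betti number does. Each
$G_p$ has an infinite amenable normal subgroup, so it is $\ell^2$-acyclic.
Let $\partial_SN$ be the part of $\partial N$ lying over $S$. It follows that
\[
H^*(N,\partial N;\cU)\cong H^*(N,\partial_SN;\cU)\cong H^*(N;\cU).
\]
By Section~\ref{sec:chains}, the middle term is computed by the complex
$\mathrm{Hom}_G(\cC_{\ge1},\cU)$.

Suppose that $\epsilon$ exists. It is nonzero, and $\bar\cC_1$ is an $\ell^1$
sum of copies of $\ell^1G\subset\ell^2G$. So some component of $\epsilon$ is a
nonzero equivariant $1$-cocycle with values in $\cU$. Our complex has no
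cochains of degree zero, hence $b_1^{(2)}(N)>0$. By Poincar\'e duality,
$b^{(2)}_{n-1}(N,\partial N)>0$. A nonzero column of the harmonic projection
then gives a class in $H^{n-1}(N,\partial N;\ell^2G)$ that stays nonzero over
$\cU$. Represent it by a closed equivariant $\ell^2G$-valued form $\eta$
supported in $\mathrm{Int}\,X_0$. This form is bounded by compactness of $N$.
Since $n-1\ge2$, the cocycle $c=I\eta$ is bounded by \eqref{eq:sd}. So $c$
extends to $\bar\cC_{n-1}$ and vanishes on $\partial\bar\cC_n$.

Define $K_x\colon\cC_k\to\bar\cC_{k+1}$ by
$K_x\sigma=\cone_\sigma(\sigma-\epsilon_x\sigma)$ for $k=1$, and by
$K_x\sigma=\cone_\sigma(\sigma-K_x\partial\sigma)$ for $k\ge2$. The identities
$\partial\epsilon_x=\partial$ and $\epsilon_x\partial=0$ show inductively that
the chains being coned are cycles. Hence $\partial K_x+K_x\partial$ is the
identity in degrees at least two, and $c=\delta(c\circ K_x)$ for almost every
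$x$. But $x\mapsto c\circ K_x$ is an equivariant $(n-2)$-cochain with values
in $L^0(\Omega,\ell^2G)\subset\cU$. So the class of $c$ vanishes over $\cU$, a
contradiction.
\end{proof}

\small
\begin{thebibliography}{BFS2}

\bibitem[Ada]{Ada} S.~Adams, \emph{Indecomposability of equivalence relations
generated by word hyperbolic groups}, Topology \textbf{33} (1994).

\bibitem[BFS1]{BFS1} U.~Bader, A.~Furman, and R.~Sauer, \emph{Integrable
measure equivalence and rigidity of hyperbolic lattices}, Invent. Math.
\textbf{194} (2013).

\bibitem[BFS2]{BFS2} U.~Bader, A.~Furman, and R.~Sauer, \emph{Lattice
envelopes}, Duke Math. J. \textbf{169} (2020).

\bibitem[BDM]{BDM} J.~Behrstock, C.~Dru\c{t}u, and L.~Mosher, \emph{Thick
metric spaces, relative hyperbolicity, and quasi-isometric rigidity}, Math.
Ann. \textbf{344} (2009).

\bibitem[Bel]{Bel} I.~Belegradek, \emph{Rigidity and relative hyperbolicity of
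real hyperbolic hyperplane complements}, Pure Appl. Math. Q. \textbf{8}
(2012).

\bibitem[CTY]{CTY} I.~Chifan, K.~Toyosawa, and Z.~Yang, \emph{Relative
biexactness for relative hyperbolic groups and some applications},
arXiv:2608.23991.

\bibitem[Fur1]{Fur1} A.~Furman, \emph{Gromov's measure equivalence and
rigidity of higher rank lattices}, Ann. of Math. \textbf{150} (1999).

\bibitem[Fur2]{Fur2} A.~Furman, \emph{Mostow--Margulis rigidity with locally
compact targets}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem[Gab]{Gab} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations
d'\'equivalence et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002).

\bibitem[Grf]{Grf} B.~Groff, \emph{Quasi-isometries, boundaries and
JSJ-decompositions of relatively hyperbolic groups}, J. Topol. Anal.
\textbf{5} (2013).

\bibitem[Gro]{Gro} M.~Gromov, \emph{Volume and bounded cohomology}, Publ.
Math. IH\'ES \textbf{56} (1982).

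\bibitem[IY]{IY} H.~Inoue and K.~Yano, \emph{The Gromov invariant of
negatively curved manifolds}, Topology \textbf{21} (1982).

\bibitem[Kid]{Kid} Y.~Kida, \emph{Measure equivalence rigidity of the mapping
class group}, Ann. of Math. \textbf{171} (2010).

\bibitem[LKM]{LKM} N.~Lazarovich, Suraj Krishna M~S, and M.~Mj, \emph{Average
distortion of commensurators of hyperbolic groups}, arXiv:2606.27085.

\bibitem[LRS]{LRS} N.~Lazarovich, G.~Rahamim, and A.~Sisto, \emph{Finite index
rigidity of relatively hyperbolic groups}, arXiv:2509.04323.

\bibitem[L\"uc]{Luc} W.~L\"uck, \emph{$L^2$-invariants: theory and
applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[MS]{MS} J.~M.~Mackay and A.~Sisto, \emph{Maps between relatively
hyperbolic spaces and between their boundaries}, arXiv:2012.11902.

\bibitem[Mj]{Mj} M.~Mj, \emph{Pattern rigidity and the Hilbert--Smith
conjecture}, Geom. Topol. \textbf{16} (2012).

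\bibitem[OAI]{OAI} OpenAI, \emph{The Hilbert--Smith conjecture in every finite
dimension}, preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem[Par]{Par} J.~Pardon, \emph{The Hilbert--Smith conjecture for
three-manifolds}, J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem[Sak]{Sak} H.~Sako, \emph{Measure equivalence rigidity and
bi-exactness of groups}, J. Funct. Anal. \textbf{257} (2009).

\bibitem[Zim]{Zim} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups},
Birkh\"auser, 1984.

\end{thebibliography}
\end{document}
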